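\documentclass[a4paper]{article}
\usepackage{amsthm,amssymb,amsmath,amsfonts}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\def\N{\mathbb N}
\def\Z{\mathbb Z}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\Pb{\mathbb P}
\def\E{\mathbb E\,}
\def\bP{{\mathbf P}_d}
\def\NN{{\mathcal N}}
\def\FF{{\mathcal F}}
\def\eps{\varepsilon}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\fl}{fl}

\title{Mean, variance and Central Limit Theorem for the number of real roots of Kac random polynomial systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We count the real roots of $m$ polynomials in $m$ variables whose exponents fill the $d$-th dilate of a lattice polytope and whose coefficients are independent copies of any centered variable of finite variance, for instance random signs. As $d\to\infty$, the mean and the variance are asymptotic to universal multiples of $(\log d)^m$ times the number of flags of the polytope, and a Central Limit Theorem holds at the optimal rate.\\

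AMS Classification Primary 60F05, 30C15, Secondary 60G60, 14P05, 14M25.
\end{abstract}

\tableofcontents

\section{Introduction}
The oldest model of a random polynomial is $\sum_{j\le d}\xi_jx^j$ with independent and identically distributed coefficients. After the work of Bloch and P\'olya \cite{BP} and of Littlewood and Offord \cite{LO}, Kac \cite{Kac} proved that in the Gaussian case it has $(\frac2\pi+o(1))\log d$ real roots on average. Erd\H{o}s and Offord \cite{EO} obtained the same law for random signs, and Ibragimov and Maslova \cite{IM} for general centered coefficients. Maslova \cite{M1,M2} then found the variance, $(\frac4\pi(1-\frac2\pi)+o(1))\log d$, and proved a Central Limit Theorem (CLT). More recent results in one variable include a bounded error term for the mean \cite{NNV}, and CLTs with general coefficients for polynomials of Kac type \cite{NV} and for Weyl polynomials \cite{AN}.

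For systems of equations, the theory has grown around the Gaussian model of Kostlan, Shub and Smale, which is invariant under rotations. Its mean number of real roots is $d^{m/2}$ \cite{SS}. The asymptotic variance was found by Armentano, Aza\"is, Dalmao and Le\'on \cite{AADL1} and by Letendre and Puchol \cite{LP}. The CLT is due to Armentano, Aza\"is, Dalmao and Le\'on \cite{AADL2}, whose paper is the starting point of this one. Ancona, Gass, Letendre and Stecconi \cite{AGLS} have since obtained all the cumulants for a large class of Gaussian fields with a stationary scaling limit.

Much less is known about the direct analogue of Kac's model, a system whose coefficients all have the same law. The only asymptotic formula we know of is the mean computed by Edelman and Kostlan \cite[Section 7]{EK}, for Gaussian coefficients and exponents in a cube, where the problem reduces to one variable. Upper bounds on the mean for sparse Gaussian systems are given in \cite{BET,ETT}. For random signs, Kozma and Zeitouni \cite{KZ} showed that $m+1$ polynomials in $m$ variables are unlikely to share a root.

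\medskip

Here we extend the theorems of Kac, Ibragimov and Maslova to square systems of any size, with any Newton polytope and any centered coefficient law of finite variance. We are not aware of an earlier result on the variance or the limit law of these systems for $m\ge2$, even with Gaussian coefficients. The number of complex roots is governed by the volume of the polytope \cite{Kou}. The number of real roots turns out to be governed by its number of flags.

Neither invariance nor the Wiener chaos is available. We cut the real torus into cells indexed by the flags and show that distant cells depend on essentially disjoint sets of coefficients. The main difficulty is to bound the moments of the number of roots in one cell when the coefficients are discrete. In one variable Jensen's formula does this. For systems we prove a substitute which holds on analytic sets, and apply it to one equation at a time.

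Several ideas come from elsewhere. The stability of zero sets is used as in Nazarov and Sodin \cite{NS}. Its combination with a localization of the coefficients appears, in one variable, in \cite{AN}. The proper projections of controlled size in Section \ref{s:jensen} are inspired by the Weierstrass polydiscs of Binyamini and Novikov \cite{BN}. The normal approximation follows Barbour, Karo\'nski and Ruci\'nski \cite{BKR}.\\

\noindent\textbf{Outline of the paper:}
Section 2 states the results and Section 3 describes the strategy. Section 4 introduces the cells and the limit field. The theorems are proved in Section 5, except for three technical statements whose proofs occupy Section 6.

\noindent\textbf{Some remarks on the notation:}
We let $\N=\{0,1,\dots\}$ and $\R^*=\R\setminus\{0\}$, and we write $\|X\|_p$ for the $L^p$ norm of a random variable. The positive constants $C$ and $c$ may vary between occurrences. They may depend on the dimension, the polytope, the law of the coefficients and the exponent $p$, but never on $d$ or on the cell under study. Throughout, $d$ is large.

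\section{Main results}
Let $m\ge1$ and let $\Delta\subset\R^m$ be a convex polytope of dimension $m$ with vertices in $\Z^m$. Set $A_d=d\Delta\cap\Z^m$. A \emph{Kac system} is $\bP=(P_1,\dots,P_m)$ with
\[
P_\ell(x)=\sum_{j\in A_d}\xi_{\ell,j}\,x^j,\qquad \ell=1,\dots,m,
\]
where $x^j=x_1^{j_1}\cdots x_m^{j_m}$ and the $\xi_{\ell,j}$ are independent copies of a real random variable $\xi$ with
\[
\E\xi=0,\qquad \E\xi^2=1.
\]
We denote by $N_d$ the number of isolated roots of $\bP$ in $(\R^*)^m$. The word ``isolated'' is needed because, for discrete $\xi$, two equations coincide with positive probability. Milnor's bound \cite{Mil} on the number of components of a real algebraic set gives
\begin{equation}\label{e:milnor}
N_d\le Cd^m.
\end{equation}

A \emph{flag} of $\Delta$ is a chain of faces $F_0\subset F_1\subset\dots\subset F_m=\Delta$ with $\dim F_k=k$. Let $\fl(\Delta)$ be the number of flags and let
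\[
c_m=\frac{\Gamma\left(\frac{m+1}2\right)}{m!\,\pi^{(m+1)/2}}.
\]

\begin{theorem}\label{t:main}
There is a constant $0<V_m<\infty$, depending only on $m$, such that for every $\Delta$ and every $\xi$ as above
\[
\lim_{d\to\infty}\frac{\E N_d}{(\log d)^m}=c_m\fl(\Delta),\qquad
\lim_{d\to\infty}\frac{\Var(N_d)}{(\log d)^m}=V_m\fl(\Delta).
\]
The standardized number of roots
\[
\widetilde N_d=\frac{N_d-\E N_d}{\sqrt{\Var(N_d)}}
\]
converges to the standard normal law, in distribution and with all its moments. Its $1$-Wasserstein distance to that law lies between $c(\log d)^{-m/2}$ and $C(\log d)^{-m/2}$.
\end{theorem}

The constant $V_m$ is given in \eqref{e:Vm}. A segment has two flags and $c_1=1/\pi$, so for $m=1$ we find the classical laws. The cube has $2^mm!$ flags, in agreement with \cite{EK}. Polynomials of total degree $d$ correspond to the simplex, which has $(m+1)!$ flags. For instance, two plane curves of degree $d$ with random coefficients $\pm1$ meet in about $\frac3{2\pi}(\log d)^2$ real points. Flags play a similar role for random polytopes \cite{BB} and for the volume growth of Hilbert geometries \cite{VW}.

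With slightly more integrability, the law of $\xi$ affects the mean only by a bounded amount. For $m=1$ this was proved in \cite{NNV}.

\begin{theorem}\label{t:mean}
Let $N_d^G$ be the number of roots when $\xi$ is standard normal. If $\E|\xi|^{2+\eps}<\infty$ for some $\eps>0$, then $\E N_d=\E N_d^G+O(1)$.
\end{theorem}

In that case $N_d$ may be centered at $\E N_d^G$, which is an explicit integral \cite[Theorem 7.1]{EK}. Systems whose equations have different Newton polytopes are not treated here.

\section{Outline of the proof}
Write $x=\sigma e^{-u}$ coordinatewise, with $\sigma\in\{\pm1\}^m$ and $u\in\R^m$. The barycentric subdivision of the normal fan of $\Delta$ cuts the space of $u$ into one cone for each flag. In such a cone, the monomials that matter at $x$ lie at distances of order $\lambda_1\ge\dots\ge\lambda_m$ from the faces $dF_0,\dots,dF_{m-1}$, where $1\le\lambda_k\le d$. Taking these scales dyadic, we get about $(\log_2d)^m/m!$ cells for each flag and each $\sigma$.

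In most cells the scales are well separated. There the polytope looks like an orthant, whatever the flag, and the system is close to one fixed stationary Gaussian field. This accounts for the factor $\fl(\Delta)(\log d)^m$.

Two estimates are then needed in all the cells. The first says that the number of roots survives small perturbations, except with a probability which is a small negative power of $\lambda_1$. The second says that its moments are at most a power of $\log(2\lambda_1)$. Together they give uniform moment bounds. They also allow us to write $N_d-\E N_d$ as a sum of locally dependent variables plus a remainder which is bounded in every $L^p$. The theorems follow from this decomposition.

\section{Preliminaries}

\subsection{Flag coordinates}
For each proper face $F$ of $\Delta$, fix $u_F\in\Z^m$ such that $\langle u_F,\cdot\rangle$ attains its minimum over $\Delta$ exactly on $F$. Put
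\[
y_F(j)=\langle u_F,j\rangle-d\min_\Delta\langle u_F,\cdot\rangle .
\]
This function maps $A_d$ into $\N$.

Fix a flag and let $v$ be the vertex $F_0$. For $k=1,\dots,m$ write
\[
u_k=u_{F_{k-1}},\qquad y_k(j)=y_{F_{k-1}}(j)=\langle u_k,j-dv\rangle .
\]
Choose a vertex $v_k$ of $F_k$ outside $F_{k-1}$ and set $b_k=v_k-v$. Then
\begin{equation}\label{e:tri}
\langle u_i,b_k\rangle=0\ \text{ for } i>k,\qquad \langle u_i,b_k\rangle\ge1\ \text{ for } i\le k .
\end{equation}
Hence $j\mapsto(y_1(j),\dots,y_m(j))$ is an injection of $A_d$ into $\N^m$. If a linear form $\psi$ vanishes on $b_1,\dots,b_{k-1}$, then
\begin{equation}\label{e:dom}
|\psi(j-dv)|\le C_\psi\, y_k(j),\qquad j\in d\Delta,
\end{equation}
as one checks on the vertices. In particular $y_k\le Cy_i$ for $i\le k$. Also $y_k\le Cd$.

As the flag varies, the cones spanned by $u_1,\dots,u_m$ form the barycentric subdivision of the normal fan of $\Delta$. They cover $\R^m$ and have disjoint interiors.

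\subsection{The cells}
Let $n=\lfloor\log_2d\rfloor$. A \emph{cell} $Q$ consists of a flag, a sign vector $\sigma\in\{\pm1\}^m$ and integers
\[
n=r_0\ge r_1\ge\dots\ge r_m\ge0 .
\]
The number of cells is
\begin{equation}\label{e:number}
2^m\fl(\Delta)\binom{n+m}{m}\sim\frac{2^m\fl(\Delta)}{m!}\,n^m .
\end{equation}
For each $c>0$ we also have, uniformly in $d$,
\begin{equation}\label{e:summable}
\sum_Q2^{-cr_1}\le C .
\end{equation}

Given a cell, set
\[
\lambda_k=2^{r_k},\qquad \Lambda=\lambda_1\cdots\lambda_m,\qquad \mu=\lambda_1^{-1/2}.
\]
Let $I_k=[\frac12,1]$ if $r_k<r_{k-1}$ and $I_k=[0,1]$ if $r_k=r_{k-1}$, and put $B_Q=I_1\times\dots\times I_m$. To $s\in B_Q$ with $s_k<\lambda_k$ for all $k$ we attach the point
\[
x(s)=\sigma\exp\Big(-\sum_ka_ku_k\Big)\in(\R^*)^m,\qquad\text{where } e^{-a_k}=1-\frac{s_k}{\lambda_k}.
\]
When $r_{k-1}$ is fixed and $r_k$ varies, the intervals $I_k/\lambda_k$ tile $[0,1]$. So the images of the boxes $B_Q$ tile $(\R^*)^m$. We order the cells and assign each point to the first image containing it. Let $X_Q$ be the number of isolated roots assigned to $Q$, so that
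\[
N_d=\sum_QX_Q .
\]

Up to a non-vanishing factor, $\bP(x(s))$ equals the polynomial map $G_Q$ with components
\[
G_{Q,\ell}(s)=\sum_{j\in A_d}\xi_{\ell,j}\varphi_j(s),\qquad
\varphi_j(s)=\frac{\sigma^{j-dv}}{\sqrt\Lambda}\prod_{k=1}^m\Big(1-\frac{s_k}{\lambda_k}\Big)^{y_k(j)} .
\]

We now place exponents and cells in a common space, with one coordinate for each facet $F$ of $\Delta$ and with the sup norm. Put
\[
\pi_F(j)=\log_2(1+y_F(j)),\qquad \pi_F(Q)=r_{k(F)},
\]
where $k(F)=\min\{k:F_k\not\subset F\}$, and
\[
J(Q,L)=\{j\in A_d:|\pi(j)-\pi(Q)|\le L\}.
\]
Every face is the intersection of the facets containing it, so $k(F)$ takes each of the values $0,\dots,m$. Thus every $r_k$ is a coordinate of $\pi(Q)$, and
\begin{equation}\label{e:growth}
\#\{Q':|\pi(Q')-\pi(Q)|\le L\}\le CL^m,\qquad L\ge1 .
\end{equation}

\subsection{Size of the weights}
Let $\Omega_Q(h)=\{s\in\C^m:\dist(s_k,I_k)\le h\text{ for all }k\}$. The next lemma is proved in Section \ref{s:weights}.

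\begin{lemma}\label{l:weights}
There is $h>0$ such that the following holds for every cell, with $\omega_j=\sup_{\Omega_Q(2h)}|\varphi_j|$.
\begin{enumerate}
\item We have $\omega_j\le C\Lambda^{-1/2}\exp\big(-c\sum_ky_k(j)/\lambda_k\big)$. In particular $\omega_j\le C\mu$ and $\sum_j\omega_j^2\le C$.
\item For $L\ge1$ we have $\sum_{j\notin J(Q,L)}\omega_j^2\le C2^{-L}$.
\item For $s\in B_Q$ we have $\sum_j\varphi_j(s)^2\ge c$. If moreover $\dist(s,\partial B_Q)\ge\eta$, then for all unit vectors $w\in\R^m$ and all $\theta\in\R^2$,
\[
\sum_j\big(\theta_0\varphi_j(s)+\theta_1\partial_w\varphi_j(s)\big)^2\ge c\,\eta^C|\theta|^2 .
\]
\end{enumerate}
\end{lemma}

Write $\|G\|=\sup_{\Omega_Q(h)}|G|$. For holomorphic $G$, the mean value property bounds $\|G\|^2$ by $C$ times the integral of $|G|^2$ over $\Omega_Q(2h)$. Hence, for $J\subset A_d$,
\begin{equation}\label{e:sup}
\E\Big\|\sum_{j\in J}\xi_{\ell,j}\varphi_j\Big\|^2\le C\sum_{j\in J}\omega_j^2 .
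\end{equation}
The same holds with $3h/2$ in place of $h$ in the definition of the norm.

\subsection{Stability of the roots}
For a smooth map $G:B_Q\to\R^m$ define
\begin{align*}
|G|_1&=\max_{s\in B_Q,\,|w|=1}\big(|G(s)|+|\partial_wG(s)|\big),\\
\kappa(G)&=\min\Big\{\min_{\partial B_Q}|G|,\ \min_{s\in B_Q,\,|w|=1}\big(|G(s)|+|\partial_wG(s)|\big)\Big\}.
\end{align*}
If $\kappa(G)>0$, all zeros of $G$ are non-degenerate and interior to $B_Q$. In particular, when $\kappa(G_Q)>0$, the variable $X_Q$ is the number of zeros of $G_Q$ in $B_Q$.

Suppose that $G$ extends holomorphically to $\Omega_Q(h)$. Cauchy's estimates bound its derivatives of order at most two on $B_Q$ by $C\|G\|$. Its coefficients in the basis of products of Chebyshev polynomials of the intervals $I_k$ are bounded by $C\|G\|$ times a factor decaying geometrically in the degree. The truncation $T_qG$ at degree $q$ in each variable therefore satisfies
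\begin{equation}\label{e:cheb}
|G-T_qG|_1\le Ce^{-cq}\|G\| .
\end{equation}

\begin{lemma}\label{l:stab}
If $|G-G'|_1<\kappa(G)$, then $\kappa(G')>0$, and $G$ and $G'$ have the same number of zeros in $B_Q$. If $G$ is holomorphic on $\Omega_Q(h)$, this number is at most $C\log^m(2+\|G\|/\kappa(G))$.
\end{lemma}
\begin{proof}
The function $\kappa$ is $1$-Lipschitz for $|\cdot|_1$, so it stays positive on the segment from $G$ to $G'$. By the implicit function theorem and compactness, the number of zeros is constant along this segment. For the last assertion take $G'=T_qG$, with $q$ of order $\log(2+\|G\|/\kappa(G))$. By B\'ezout's theorem $G'$ has at most $(mq)^m$ non-degenerate zeros.
\end{proof}

\subsection{The limit field}
Let $\Xi=(\Xi_1,\dots,\Xi_m)$ have independent components, each a centered stationary Gaussian field on $\R^m$ with covariance
\[
\rho(t)=\prod_{k=1}^m\sech(t_k/2).
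\]
For $m=1$ this is the usual limit of Kac polynomials, see \cite{DPSZ}. Let $\NN(B)$ be the number of zeros of $\Xi$ in $B$.

\begin{lemma}\label{l:limit}
We have $\E\NN(B)=\iota\Vol(B)$ with $\iota=2^{-m}m!\,c_m$, and
\[
\liminf_{T\to\infty}T^{-m}\Var\big(\NN([0,T]^m)\big)\ge\tfrac29\,4^m\iota^2>0 .
\]
\end{lemma}
The proof is in Section \ref{s:rice}.

\section{Proof of Theorems \ref{t:main} and \ref{t:mean}}

\subsection{The roots in one cell}
We begin with the two estimates announced in Section 3. The first is the stability estimate.

\begin{proposition}\label{p:trans}
For every cell and every $\delta\ge\mu$ we have $\Pb(\kappa(G_Q)\le\delta)\le C\delta^c$.
\end{proposition}
\begin{proof}
Let $Y=\sum_j\xi_{\ell,j}z_j$, where $z_j\in\R^q$, $q\in\{1,2\}$, $|z_j|\le C\mu$ and $\sum_j\langle\theta,z_j\rangle^2\ge\gamma|\theta|^2$. Since $|\E e^{it\xi}|\le e^{-t^2/4}$ for small $t$, Esseen's concentration inequality \cite{Ess} gives, for $\delta\ge\mu$,
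\begin{equation}\label{e:esseen}
\Pb(|Y|\le C\delta)\le C\delta^q\int_{|\theta|\le c/\delta}|\E e^{i\langle\theta,Y\rangle}|\,d\theta\le C\delta^q\gamma^{-q/2}.
\end{equation}
Write $G=G_Q$. We show that $\Pb(\kappa(G)\le\eps^A)\le C\eps$ whenever $\eps$ is small and $\eps^A\ge\mu$, where $A\ge m+1$ is a constant chosen below. By \eqref{e:sup} we may work on the event $\|G\|\le1/\eps$.

Put $\delta_1=\eps^m$ and take an $\eps\delta_1$-net of $\partial B_Q$ with at most $C(\eps\delta_1)^{1-m}$ points. If $|G|\le\delta_1$ somewhere on $\partial B_Q$, then $|G|\le C\delta_1$ at a point of the net. The $m$ components of $G$ are independent. By Lemma \ref{l:weights} and \eqref{e:esseen} with $q=1$, this event has probability at most
\[
C(\eps\delta_1)^{1-m}\delta_1^m=C\eps .
\]
Outside it, $|G|>\delta_1/2$ within distance $\eta=c\,\eps^{m+1}$ of $\partial B_Q$.

Next put $\delta_2=\eps^A$. Take an $\eps\delta_2$-net of the set of pairs $(s,w)$ with $s\in B_Q$, $\dist(s,\partial B_Q)\ge\eta$ and $|w|=1$. This set has dimension $2m-1$. We apply \eqref{e:esseen} with $q=2$ and $\gamma=c\eta^C$ to each pair $(G_\ell(s),\partial_wG_\ell(s))$. The probability that $|G(s)|+|\partial_wG(s)|\le\delta_2$ somewhere on the set is at most
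\[
C(\eps\delta_2)^{1-2m}\big(\eta^{-C}\delta_2^2\big)^m\le C\eps^{-C}\delta_2 .
\]
This is at most $C\eps$ if $A$ is large enough.
\end{proof}

Proposition \ref{p:trans} says nothing about events of probability smaller than a power of $\mu$, on which \eqref{e:milnor} is much too weak. The second estimate deals with them. It is proved in Section \ref{s:apriori}.

\begin{proposition}\label{p:apriori}
For every $p\ge1$ and every cell, $\|X_Q\|_p\le C(1+r_1)^C$.
\end{proposition}

Let $M_Q=\|G_Q\|+1/\kappa(G_Q)$. By \eqref{e:sup} and Proposition \ref{p:trans}, $\Pb(M_Q\ge x)\le Cx^{-c}$ for $1\le x\le1/\mu$. On the event $M_Q<1/\mu$ we use the bound $X_Q\le C\log^m(2+M_Q)$ of Lemma \ref{l:stab}. The complement has probability at most $C2^{-cr_1}$, and there we use Proposition \ref{p:apriori} and the Cauchy--Schwarz inequality. We obtain, for every $p\ge1$,
\begin{equation}\label{e:moments}
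\|X_Q\|_p\le C .
\end{equation}

\subsection{Decomposition into locally dependent terms}
For an integer $L\ge1$, let $\FF_{Q,L}$ be the $\sigma$-field generated by the $\xi_{\ell,j}$ with $j\in J(Q,L)$. Let $\FF_{Q,0}$ be trivial.

\begin{lemma}\label{l:local}
For $0\le L\le r_1$ and $p\ge1$ we have $\|X_Q-\E(X_Q\mid\FF_{Q,L})\|_p\le C2^{-cL}$.
\end{lemma}
\begin{proof}
By \eqref{e:moments} we may assume $L\ge1$. Replace the coefficients with $j\notin J(Q,L)$ by independent copies, and call $G_Q'$ and $X_Q'$ the resulting map and count. By Jensen's inequality, the norm to be bounded is at most $\|X_Q-X_Q'\|_p$.

Lemma \ref{l:weights} and \eqref{e:sup} give $\E|G_Q-G_Q'|_1^2\le C2^{-L}$. As $2^{-L/4}\ge\mu$, Lemma \ref{l:stab} and Proposition \ref{p:trans} yield
\[
\Pb(X_Q\ne X_Q')\le\Pb\big(\kappa(G_Q)\le2^{-L/4}\big)+\Pb\big(|G_Q-G_Q'|_1\ge2^{-L/4}\big)\le C2^{-cL}.
\]
We conclude by \eqref{e:moments} and the Cauchy--Schwarz inequality.
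\end{proof}

For $1\le L\le r_1$ define
\[
D_{Q,L}=\E(X_Q\mid\FF_{Q,L})-\E(X_Q\mid\FF_{Q,L-1}),
\]
and put $\overline X_Q=\sum_{L=1}^{r_1}D_{Q,L}$ and $S=\sum_Q\overline X_Q$. The variable $D_{Q,L}$ is centered and $\FF_{Q,L}$-measurable. By Lemma \ref{l:local},
\begin{equation}\label{e:D}
\|D_{Q,L}\|_p\le C2^{-cL},\qquad \|X_Q-\E X_Q-\overline X_Q\|_p\le C2^{-cr_1}.
\end{equation}
Summing with \eqref{e:summable}, we get
\begin{equation}\label{e:rem}
\|N_d-\E N_d-S\|_p\le C .
\end{equation}

We write $(Q,L)\sim(Q',L')$ when $|\pi(Q)-\pi(Q')|\le L+L'$. Otherwise $J(Q,L)$ and $J(Q',L')$ are disjoint. Hence two families of variables $D_{Q,L}$ with no relation $\sim$ between them are independent. With \eqref{e:D}, this gives
\begin{equation}\label{e:cov}
|\Cov(\overline X_Q,\overline X_{Q'})|\le C2^{-c|\pi(Q)-\pi(Q')|}.
\end{equation}

\subsection{Mean and variance}
Call a cell \emph{$R$-deep} if $r_m\ge R$ and $r_{k-1}-r_k\ge R$ for $k=1,\dots,m$. At most $CRn^{m-1}$ cells are not $R$-deep. For $z\in\Z^m$ put
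\[
E_z=(\log2)\,(z+[0,1]^m),\qquad \gamma(z)=\Cov(\NN(E_0),\NN(E_z)).
\]

\begin{proposition}\label{p:deep}
Fix a flag, sign vectors $\sigma,\sigma'$ and $z\in\Z^m$. Let $Q$ and $Q'$ be cells with this flag, with signs $\sigma$ and $\sigma'$, and with $r'_k=r_k+z_k$ for $k\ge1$. If $Q$ is $R$-deep and $R\to\infty$, then, uniformly in $d$ and $Q$,
\[
\E X_Q\to\iota(\log2)^m,\qquad \Cov(X_Q,X_{Q'})\to\mathbf 1_{\{\sigma=\sigma'\}}\gamma(z).
\]
\end{proposition}
\begin{proof}
We argue along an arbitrary sequence of such cells with $R\to\infty$. Eventually $B_Q=B_{Q'}=[\frac12,1]^m$.

Fix a compact subset of $(0,\infty)^m$. We claim that, eventually, every $j\in\Z^m$ for which $(y_k(j)/\lambda_k)_k$ lies in this set belongs to $A_d$. We must check that $y_F(j)\ge0$ for each facet $F$. If $k=k(F)\ge1$, then $F\cap F_k=F_{k-1}$, and \eqref{e:tri} shows that $y_F=\sum_{i\ge k}\beta_iy_i$ with $\beta_k>0$. The first term dominates, because $\lambda_i/\lambda_k\to0$ for $i>k$. If $k(F)=0$, then $y_F\ge d-C\sum_iy_i$ and $\lambda_1/d\to0$. The claim follows.

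All the $\lambda_k$ tend to infinity. So, in each of the $2^m$ classes of $j-dv$ modulo $2\Z^m$, the points $(y_k(j)/\lambda_k)_k$, $j\in A_d$, become equidistributed in the positive orthant, with the same density for every class. By Riemann sums, for $s,s'\in(0,\infty)^m$,
\[
\frac1\Lambda\sum_{j\in A_d}(\sigma\sigma')^{j-dv}\prod_k\Big(1-\frac{s_k}{\lambda_k}\Big)^{y_k(j)}\Big(1-\frac{s_k'}{\lambda_k}\Big)^{y_k(j)}
\longrightarrow\frac{\mathbf 1_{\{\sigma=\sigma'\}}}{|\det(u_1,\dots,u_m)|}\prod_k\frac1{s_k+s_k'} .
\]
The weights tend to zero uniformly, so Lindeberg's theorem gives the convergence of finite dimensional distributions at real points. Tightness for $\|\cdot\|$ follows from \eqref{e:sup} and Montel's theorem. Therefore $(G_Q(s),G_{Q'}(s))$ converges in law to $(H_\sigma(s),H_{\sigma'}(2^{-z}s))$, up to a constant factor on each entry. Here $2^{-z}s=(2^{-z_k}s_k)_k$, and the $H_\sigma$ are independent Gaussian analytic maps whose components are independent with covariance $\prod_k(s_k+s_k')^{-1}$.

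With $s_k=e^{-t_k}$, the field $H_\sigma(s)\prod_k\sqrt{2s_k}$ has the law of $\Xi(t)$. The box $2^{-z}[\frac12,1]^m$ corresponds to $E_z$.

By Proposition \ref{p:trans} and the continuity of $\kappa$, both limits have $\kappa>0$ almost surely. By Lemma \ref{l:stab}, $(X_Q,X_{Q'})$ converges in law to the pair of numbers of zeros of the limits. The moments converge by \eqref{e:moments}.
\end{proof}

From Proposition \ref{p:deep}, \eqref{e:moments} and \eqref{e:number} we get
\[
\E N_d\sim\frac{2^m\fl(\Delta)}{m!}\,n^m\,\iota(\log2)^m\sim c_m\fl(\Delta)(\log d)^m .
\]

We turn to the variance. Fix $L$, let $Q$ be $R$-deep with $R>2L$, and suppose that $|\pi(Q')-\pi(Q)|\le L$. The coordinates of $\pi(Q)$ take $m+1$ values, more than $2L$ apart, and those of $\pi(Q')$ take at most $m+1$ values. So the function $k(F)$ is the same for $Q$ and $Q'$. It determines the flag, because $F_{k-1}$ is the intersection of the facets with $k(F)\ge k$. Thus $Q'$ has the same flag as $Q$, and $|\pi(Q')-\pi(Q)|=|r'-r|_\infty$.

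By Proposition \ref{p:deep} and \eqref{e:D}, as $R\to\infty$,
\[
\sum_{Q':\,|\pi(Q')-\pi(Q)|\le L}\Cov(\overline X_Q,\overline X_{Q'})\longrightarrow\sum_{|z|_\infty\le L}\gamma(z).
\]
Passing to the limit in \eqref{e:cov} also gives $|\gamma(z)|\le C2^{-c|z|_\infty}$. By \eqref{e:cov} and \eqref{e:growth}, the remaining cells $Q'$ contribute at most $C2^{-cL}$, and for any cell $Q$ the sum over all $Q'$ is bounded. We let $d$, then $R$, then $L$ tend to infinity, and obtain
\begin{equation}\label{e:Vm}
\frac{\Var(S)}{(\log d)^m}\to V_m\fl(\Delta),\qquad V_m=\frac{2^m}{m!\,(\log2)^m}\sum_{z\in\Z^m}\gamma(z).
\end{equation}
By stationarity, $(\log2)^{-m}\sum_z\gamma(z)$ is the limit of $T^{-m}\Var(\NN([0,T]^m))$ along the multiples of $\log 2$. So $V_m>0$ by Lemma \ref{l:limit}. Finally, \eqref{e:rem} gives
\begin{equation}\label{e:sd}
\sqrt{\Var(N_d)}=\sqrt{\Var(S)}+O(1),
\end{equation}
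which proves the variance asymptotics.

\subsection{Normal approximation}
Let $\tau^2=\Var(S)$, which is of order $n^m$, and let $W=S/\tau$. For indices $a=(Q,L)$ and $b=(Q',L')$ put
\[
U_a=\sum_{e\sim a}D_e,\qquad U_{ab}=\sum_{e\sim a\text{ or }e\sim b}D_e .
\]
Then $S-U_a$ is independent of $D_a$, and $S-U_{ab}$ is independent of $(D_a,D_b)$. By \eqref{e:growth} and \eqref{e:D},
\[
\|U_a\|_3\le CL^m,\qquad \|U_{ab}\|_3\le C(L+L')^m .
\]

Let $f$ have a bounded derivative and satisfy $|f''|\le2$. Since $\E[D_af(W-U_a/\tau)]=0$, Taylor's formula gives
\[
\E[D_af(W)]=\frac1\tau\sum_{b\sim a}\E[D_aD_bf'(W)]+O\big(\tau^{-2}\|D_a\|_3\|U_a\|_3^2\big).
\]
Comparing $f'(W)$ with $f'(W-U_{ab}/\tau)$ gives
\[
\E[D_aD_bf'(W)]=\E[D_aD_b]\,\E f'(W)+O\big(\tau^{-1}\|D_a\|_3\|D_b\|_3\|U_{ab}\|_3\big).
\]
We sum these relations, using $\sum_a\sum_{b\sim a}\E[D_aD_b]=\tau^2$ together with \eqref{e:growth} and \eqref{e:D}. The result is
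\[
|\E[Wf(W)-f'(W)]|\le C\tau^{-3}n^m\le Cn^{-m/2}.
\]
By Stein's lemma, the Wasserstein distance from $W$ to the standard normal law is at most $Cn^{-m/2}$. By \eqref{e:rem} and \eqref{e:sd}, the same is true of $\widetilde N_d$.

For the lower bound, note that $\widetilde N_d$ takes its values in a translate of the lattice $\Var(N_d)^{-1/2}\Z$. The distance to this set is a $1$-Lipschitz function whose mean under the normal law is at least $c\Var(N_d)^{-1/2}$.

It remains to bound the moments. For fixed $L$, by \eqref{e:growth}, the variables $D_{Q,L}$ split into at most $CL^m$ families of independent variables. For $p\ge2$, the Marcinkiewicz--Zygmund inequality gives
\[
\Big\|\sum_QD_{Q,L}\Big\|_p\le CL^m2^{-cL}n^{m/2}.
\]
Summing over $L$ and using \eqref{e:rem}, we see that $\widetilde N_d$ is bounded in every $L^p$. Hence all its moments converge, and Theorem \ref{t:main} is proved.\qed

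\begin{remark}\rm
The argument is unchanged if each $X_Q$ is multiplied by a real number depending only on $\sigma$. The standardized numbers of roots in the $2^m$ orthants are thus asymptotically independent and normal, and each orthant carries a fraction $2^{-m}$ of the mean and of the variance.
\end{remark}

\subsection{Comparison with the Gaussian mean}
We prove Theorem \ref{t:mean}, assuming as we may that $\eps\le1$. A superscript $G$ refers to Gaussian coefficients. By \eqref{e:summable} it is enough to show that $|\E X_Q-\E X_Q^G|\le C\mu^c$. By \eqref{e:moments} we may assume that $\mu$ is small.

Put $\delta=\mu^{\eps/5}$ and $q=\lceil C\log(1/\delta)\rceil$. By \eqref{e:cheb} and \eqref{e:sup}, $|G_Q-T_qG_Q|_1\le\delta$ except with probability $C\delta$, and the same holds for $G_Q^G$. Let $Y\in\R^D$, with $D=m(q+1)^m$, be the vector of Chebyshev coefficients of $T_qG_Q$. Then $Y=\sum_{\ell,j}\xi_{\ell,j}z_{\ell,j}$ with $|z_{\ell,j}|\le C\omega_j$.

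Let $E\subset\R^D$ be a Borel set and let $E^\delta$ be its $\delta$-neighbourhood. Mollification gives a function $g$ with $\mathbf 1_E\le g\le\mathbf 1_{E^\delta}$ whose second and third derivatives have norm at most $(CD/\delta)^3$. Replacing the coefficients by Gaussian ones one at a time, as in Lindeberg's method, we get
\[
\Pb(Y\in E)-\Pb(Y^G\in E^\delta)\le C(D/\delta)^3\sum_j\omega_j^{2+\eps}\le C(D/\delta)^3\mu^\eps\le C\delta .
\]
By Strassen's theorem, the two systems can be coupled so that $|Y-Y^G|\le\delta$ except with probability $C\delta$. Then, except with probability $C\delta$,
\[
|G_Q-G_Q^G|_1\le Cq^C\delta\le C\delta^{1/2}.
\]
Lemma \ref{l:stab} and Proposition \ref{p:trans} give $\Pb(X_Q\ne X_Q^G)\le C\delta^c$. We conclude by \eqref{e:moments}.\qed

\section{Technical proofs}

\subsection{The weights}\label{s:weights}
\begin{proof}[Proof of Lemma \ref{l:weights}]
1. Take $h\le1/8$ and $s\in\Omega_Q(2h)$. If $r_k<r_{k-1}$, then $|1-s_k/\lambda_k|\le e^{-1/(4\lambda_k)}$. Otherwise $|1-s_k/\lambda_k|\le e^{2h/\lambda_k}$.

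Let $\Sigma$ be the sum of $y_k/\lambda_k$ over the indices of the first kind. For any $k$, the least $i$ with $r_i=r_k$ is either $0$ or of the first kind. So $y_k/\lambda_k\le C(1+\Sigma)$ by \eqref{e:dom} and the bound $y_k\le Cd$. If $h$ is small enough, it follows that
\[
\log\big(\sqrt\Lambda\,\omega_j\big)\le-\tfrac14\Sigma+Ch(1+\Sigma)\le C-c\sum_k\frac{y_k}{\lambda_k}.
\]
The bound on $\sum_j\omega_j^2$ follows by summing over $y\in\N^m$.

\medskip
2. We may assume that $L$ is large. Fix a facet $F$ and let $k=k(F)$.

Consider first the $j$ with $1+y_F(j)>2^L\lambda_k$. There are none if $k=0$. If $k\ge1$, they satisfy $y_k\ge c2^L\lambda_k$ by \eqref{e:dom}, and they contribute at most $C\exp(-c2^L)$.

Consider next the $j$ with $1+y_F(j)<2^{-L}\lambda_k$. For these, $y_F$ takes at most $2^{-L}\lambda_k$ values. Let $i$ be the least index with $\langle u_F,b_i\rangle\ne0$. By \eqref{e:tri}, $j$ is determined by $y_F(j)$ and the $y_{i'}(j)$ with $i'\ne i$. If $k\ge1$, then $i=k$, and summing over these coordinates gives at most $C2^{-L}$. If $k=0$, then $y_F(dv)\ge d$ while $y_F(j)\le d/2$, so $y_i(j)\ge cd$ by \eqref{e:dom}. The contribution is then at most
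\[
C2^{-L}\frac d{\lambda_i}\,e^{-cd/\lambda_i}\le C2^{-L}.
\]

\medskip
3. Consider the points $j=dv+\sum_kq_kb_k$ with integers $0\le q_k\le\lambda_k/(2m)$. They belong to $A_d$ and there are at least $c\Lambda$ of them. By \eqref{e:tri} they satisfy $y_i(j)\le C\lambda_i$, and $y_i(j)=0$ when $\lambda_i=1$. Hence $|\varphi_j(s)|\ge c\Lambda^{-1/2}$ on $B_Q$, which proves the first bound.

For the second bound we allow $0\le q_k\le\lceil\lambda_k/(2m)\rceil$. These points are still in $A_d$ and satisfy $y_i(j)\le C\lambda_i$. As $s_i\le1-\eta$, we have $|\varphi_j(s)|\ge c\eta^C\Lambda^{-1/2}$. Moreover
\[
\theta_0\varphi_j+\theta_1\partial_w\varphi_j=\varphi_j\Big(\theta_0-\theta_1\sum_iw_i'\,\frac{y_i(j)}{\lambda_i}\Big),\qquad w_i'=\frac{\lambda_iw_i}{\lambda_i-s_i},
\]
and $|w'|\ge1$. By \eqref{e:tri}, the vector $(y_i/\lambda_i)_i$ is the image of $(q_k/\lambda_k)_k$ under a triangular matrix with bounded entries and with diagonal entries at least $1$. When $q$ is uniformly distributed, the $q_k/\lambda_k$ are independent and bounded, with variances at least $c$. The bracket then has variance at least $c\theta_1^2|w'|^2$ and mean $\theta_0+O(|\theta_1||w'|)$. Its mean square is therefore at least $c|\theta|^2$.
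\end{proof}

\subsection{A Jensen inequality on analytic sets}\label{s:jensen}
Let $B(z,R)$ be the open ball in $\C^N$ and let $B(R)=B(0,R)$. For a complex analytic set $Z$ of pure dimension $k$, $\Vol$ is the $2k$-dimensional measure, which is the cardinality if $k=0$. We use the following classical facts, for which see \cite{Chi}.
\begin{itemize}
\item[(a)] The ratio $\Vol(Z\cap B(z,R))/R^{2k}$ is non-decreasing in $R$, and it is at least $c$ if $z\in Z$. If $Z$ is algebraic, it is at most $C\deg Z$.
\item[(b)] A proper linear projection of $Z$ to a ball of $\C^k$ is a finite branched covering. The product over the fibres of a holomorphic function on $Z$ is holomorphic on that ball.
\item[(c)] Suppose that $f$ is holomorphic and vanishes identically on no component of $Z$. Then $Z\cap\{f=0\}$ is empty or of pure dimension $k-1$. By the Poincar\'e--Lelong formula, its volume in a ball is at most $C\int|\log|f|-t|\,d\Vol$. Here $t$ is any real number, the integral is over the part of $Z$ in a larger concentric ball, and $C$ depends on $N$ and the two radii.
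\end{itemize}

\begin{lemma}\label{l:jensen}
Let $1\le k\le N$ and $0<2\beta<R\le2$. There is $C_0=C_0(N,\beta)$ with the following property. Let $Z\subset B(R)$ be analytic of pure dimension $k$ with $\Vol(Z)\le M$, where $M\ge2$. Let $t\ge1$ and let $f$ be holomorphic on $B(R)$, with $|f|\le e^t$ and
\begin{equation}\label{e:small}
\Vol\{z\in Z\cap B(R-\beta):|f(z)|<e^{-t}\}\le M^{-C_0}.
\end{equation}
Then $Z\cap\{f=0\}\cap B(R-2\beta)$ is empty or of pure dimension $k-1$, and its volume is at most $M^{C_0}t$.
\end{lemma}
\begin{proof}
In this proof the constants depend only on $N$ and $\beta$. Let $\eps=c_0/M$ with $c_0$ small. We show that, for every $z_0\in B(R-\frac32\beta)$,
\begin{equation}\label{e:L1}
\int_{Z\cap B(z_0,\eps/2)}(t-\log|f|)\,d\Vol\le M^Ct .
\end{equation}
The integrand is non-negative, and $B(R-\frac32\beta)$ is covered by $C\eps^{-2N}$ such balls. So \eqref{e:L1} implies that $f$ vanishes identically on no component of $Z\cap B(R-\frac32\beta)$, and the lemma follows from (c). We translate $z_0$ to the origin.

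\medskip
\noindent\textbf{Step 1: proper projections.}
By (a), the set $Z\cap B(\beta/4)$ is covered by $CM\eps^{-2k}$ balls of radius $\eps$. By averaging, there is a radius $\varrho\in[\beta/8,\beta/5]$ such that at most $CM\eps^{1-2k}$ of them meet the sphere $\partial B(\varrho)$.

Let $\Pi$ be the orthogonal projection on a uniformly random complex $k$-plane. For each center $z$ of these last balls we have $|z|\ge\beta/16$, so $\Pb(|\Pi z|\le5\eps)\le C\eps^{2k}$. Since $CM\eps<1$, some $\Pi$ satisfies $|\Pi z|>4\eps$ on $Z\cap\partial B(\varrho)$.

Choose unitary coordinates $z=(z',z'')\in\C^k\times\C^{N-k}$ with $\Pi z=z'$. For each $k\times(N-k)$ matrix $A$ with entries in $\{0,1\}$, set
\[
\Pi_Az=z'+\frac\eps N\,Az''.
\]
Then $\|\Pi_A\|\le2$, and $|\Pi_Az|>3\eps$ on $Z\cap\partial B(\varrho)$. Write $B'(w,r)$ for balls in $\C^k$. We conclude that $\Pi_A$ maps
\[
Z_A=Z\cap B(\varrho)\cap\Pi_A^{-1}\big(B'(0,3\eps)\big)
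\]
properly to $B'(0,3\eps)$. We may assume that $Z_A$ is not empty. Let $\nu$ be the number of sheets. By the area formula, $\nu\eps^{2k}\le CM$.

\medskip
\noindent\textbf{Step 2: the product over the fibres.}
Let $g(w)$ be the product of the values of $f$ on the fibre of $Z_A$ above $w$. It is holomorphic, and $|g|\le e^{\nu t}$. If $C_0$ is large, the set in \eqref{e:small} has a projection of measure smaller than that of $B'(0,\eps)$. So there is $w_0\in B'(0,\eps)$ with $|g(w_0)|\ge e^{-\nu t}$.

We apply the sub-mean value inequality to $\log|g|-\nu t\le0$ on the ball $B'(w_0,2\eps)$, which contains $B'(0,\eps)$. This gives
\[
\int_{B'(0,\eps)}(\nu t-\log|g|)\le C\eps^{2k}\nu t\le CMt .
\]
Let $J_A$ be the complex Jacobian of $\Pi_A$ on the tangent space of $Z$. By a change of variables,
\begin{equation}\label{e:JA}
\int_{Z\cap B(\eps/2)}(t-\log|f|)\,|J_A|^2\,d\Vol\le CMt .
\end{equation}

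\medskip
\noindent\textbf{Step 3: removing the Jacobian.}
At a regular point of $Z$, let $T$ be an $N\times k$ matrix whose columns form an orthonormal basis of the tangent space. By the Cauchy--Binet formula, $J_A$ is a polynomial in the entries of $A$, of degree at most one in each entry. Every $k\times k$ minor of $T$ appears among its coefficients, multiplied by $\pm(\eps/N)^i$ for some $i\le k$. The squared moduli of these minors add up to one. Such a polynomial is determined by its values at the matrices with entries in $\{0,1\}$, so $\sum_A|J_A|^2\ge c\,\eps^{2k}$. Summing \eqref{e:JA} over $A$ gives \eqref{e:L1}.
\end{proof}

\subsection{Moments of the number of roots in a cell}\label{s:apriori}
\begin{proof}[Proof of Proposition \ref{p:apriori}]
It suffices to prove that
\begin{equation}\label{e:tail}
\Pb(X_Q>K^C)\le Ce^{-cK}\qquad\text{for all integers }K\ge C(1+r_1).
\end{equation}
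By \eqref{e:milnor} we may assume that $K\le c_1d$, for any fixed $c_1>0$.

\medskip
\noindent\textbf{Step 1: a toric chart.}
Let $g_1,\dots,g_N$ be non-zero generators of the semigroup of integer points in the cone spanned by $\Delta-v$. They generate $\Z^m$ as a group, so the map $x\mapsto\zeta=(x^{g_1},\dots,x^{g_N})$ is injective on $(\C^*)^m$. The closure $U$ of its image is an irreducible algebraic variety of dimension $m$, which does not depend on $d$.

For $j\in A_d$ choose $\alpha(j)\in\N^N$ with $j-dv=\sum_i\alpha_i(j)g_i$. As $\langle u_1,g_i\rangle\ge1$, we have $c|j-dv|\le|\alpha(j)|\le Cd$. Put
\[
f_\ell(\zeta)=\sum_{j\in A_d}\xi_{\ell,j}\,\zeta^{\alpha(j)} .
\]
On the image of the torus, $f_\ell=x^{-dv}P_\ell(x)$.

Let $k_i$ be the largest $k$ with $\langle u_k,g_i\rangle>0$, and let $\Lambda_i=\lambda_{k_i}$. By \eqref{e:dom}, $\langle u_k,g_i\rangle\ge1$ for all $k\le k_i$. At the point $x(s)$ of the cell,
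\[
\zeta_i=\sigma^{g_i}\prod_{k\le k_i}(1-s_k/\lambda_k)^{\langle u_k,g_i\rangle}.
\]
Thus $\zeta_i$ has a constant sign and $0\le1-|\zeta_i|\le C/\Lambda_i$. If $\Lambda_i<\lambda_0$, the least $k$ with $\lambda_k=\Lambda_i$ has $s_k\ge\frac12$, and so $|\zeta_i|\le1-1/(2\Lambda_i)$.

The image of the cell is therefore covered by at most $C$ sets of the form
\[
\Big\{\zeta:\ \zeta_i=\zeta_i^0+\frac{z_i}{8\Lambda_i},\ z\in B(1)\Big\},
\]
with $\zeta^0$ in that image. We fix one of them, use $z$ as the coordinate, and bound the number of common zeros of $f_1,\dots,f_m$ in $U\cap B(1)$.

An affine change of coordinates preserves the degree, so $\Vol(U\cap B(2))\le C$ by (a). On $B(2)$ we have $|\zeta_i|\le1-1/(4\Lambda_i)$ if $\Lambda_i<\lambda_0$, and $|\zeta_i|\le1+1/\lambda_0$ otherwise. Treating the cases $\lambda_1<\lambda_0$ and $\lambda_1=\lambda_0$ separately, we find $|\zeta^{\alpha(j)}|\le C\exp(-c|j-dv|/\lambda_1)$. Consequently
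\begin{equation}\label{e:supf}
\E\sup_{B(2)}|f_\ell|\le C\lambda_1^m .
\end{equation}

\medskip
\noindent\textbf{Step 2: small values on a fixed analytic set.}
Let $t=2K^2$, $\beta=1/(2m)$ and $1<R\le2$. Let $Z\subset U\cap B(R)$ be a deterministic analytic subset of $B(R)$, of pure dimension $k\ge1$ and volume at most $M$. Put $Z'=Z\cap B(R-\beta)$ and $\phi(z)=\Pb(|f_\ell(z)|<e^{-t})$. We claim that
\begin{equation}\label{e:avg}
\int_{Z'}\phi\,d\Vol\le CMe^{-cK}.
\end{equation}

If $c_1$ is small, then for each $i$ the points $dv+qg_i$, $1\le q\le K$, belong to $A_d$. On $U$ their monomials are $\zeta_i^q$. Let $h_1,\dots,h_N$ be independent copies of the polynomial $\sum_{q=1}^K(\xi_q-\xi_q')\zeta^q$, where the $\xi_q,\xi_q'$ are independent copies of $\xi$. Conditioning on the other coefficients and symmetrizing, we get $\phi(z)^2\le\Pb(|h_i(\zeta_i)|\le2e^{-t})$ for each $i$. Hence
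\[
\phi(z)^{2N}\le\Pb\big(|h_i(\zeta_i)|\le2e^{-t}\text{ for all }i\big).
\]

Since $\xi$ is not constant, there is $c_2>0$ such that, except with probability $Ce^{-cK}$, every $h_i$ has a coefficient of modulus at least $c_2$. Write such a polynomial as $a\prod(\zeta-\alpha)$. Then $|a|\prod\max(1,|\alpha|)\ge2^{-K}c_2$. If $|\zeta|\le2$ and $\zeta$ is at distance at least $e^{-K}$ from every root, then $|\zeta-\alpha|\ge\frac14e^{-K}\max(1,|\alpha|)$ for each root. It follows that
\[
|h_i(\zeta)|\ge c_28^{-K}e^{-K^2}>2e^{-t}.
\]
So the set of $z\in B(2)$ where all the $|h_i(\zeta_i)|$ are at most $2e^{-t}$ is covered by $K^N$ balls of radius $C\lambda_1e^{-K}$. This radius is at most $e^{-K/2}$, because $K\ge C(1+r_1)$. By the monotonicity in (a), each of these balls meets $Z'$ in volume at most $CMe^{-K}$. Fubini's theorem now gives $\int_{Z'}\phi^{2N}\,d\Vol\le CMe^{-cK}$, and \eqref{e:avg} follows from H\"older's inequality.

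\medskip
\noindent\textbf{Step 3: one equation at a time.}
Let $R_\ell=2-\ell/m$, and define
\[
Z_0=U\cap B(2),\qquad Z_\ell=Z_{\ell-1}\cap\{f_\ell=0\}\cap B(R_\ell).
\]
We show by induction on $\ell$ that, except with probability $Ce^{-cK}$, the set $Z_\ell$ is empty or of pure dimension $m-\ell$, and has volume at most $K^{C_\ell'}$ for a constant $C_\ell'$. This is true for $\ell=0$.

Condition on $f_1,\dots,f_{\ell-1}$, and suppose that $Z_{\ell-1}$ has the stated property with $M=K^{C'_{\ell-1}}$. The polynomial $f_\ell$ is independent of $Z_{\ell-1}$. By \eqref{e:avg} and Markov's inequality, condition \eqref{e:small} fails for $Z=Z_{\ell-1}$, $f=f_\ell$ and $R=R_{\ell-1}$ with probability at most $CM^{C_0+1}e^{-cK}$. By \eqref{e:supf}, the bound $|f_\ell|\le e^t$ fails with probability at most $C\lambda_1^me^{-t}$. Both probabilities are at most $Ce^{-cK}$, after adjusting the constants. When both conditions hold, Lemma \ref{l:jensen} completes the induction step.

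For $\ell=m$ we find that, except with probability $Ce^{-cK}$, the system has at most $K^C$ zeros in $U\cap B(1)$. Adding over the sets of Step 1 gives \eqref{e:tail}.
\end{proof}

\subsection{Computations for the limit field}\label{s:rice}
\begin{proof}[Proof of Lemma \ref{l:limit}]
The matrix $A=2\,\Xi'(t)$ has independent standard normal entries and is independent of $\Xi(t)$. We have $\E|\det A|=2^{m/2}\Gamma(\frac{m+1}2)/\sqrt\pi$. The Rice formula \cite[Theorem 6.2]{AW} gives the intensity
\[
\iota=2^{-m}(2\pi)^{-m/2}\,\E|\det A|=2^{-m}m!\,c_m .
\]

For the variance, let $B=[0,T]^m$ and $H=\int_B(\Xi_1(t)^2-1)\,dt$. Since $\int_\R\sech^2(t/2)\,dt=4$,
\[
\Var(H)\sim2T^m\int\rho^2=2\cdot4^m\,T^m .
\]
Let $A_1$ be the first row of $A$. By Gaussian regression,
\[
\Xi_1(t')=\rho(t-t')\,\Xi_1(t)+\langle2\nabla\rho(t-t'),A_1\rangle+Y,
\]
where $Y$ is independent of $(\Xi(t),A)$ and has variance $1-\rho^2-4|\nabla\rho|^2$. Under the law of $A$ biased by $|\det A|$, the vector $A_1$ is isotropic, and its mean square norm is $\E|A_1|^3/\E|A_1|=m+1$. The weighted Rice formula \cite[Theorem 6.4]{AW} then yields
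\[
\Cov(\NN(B),H)=\iota\int_B\int_B\Big(\frac4m|\nabla\rho|^2-\rho^2\Big)(t-t')\,dt\,dt' .
\]
As $\int_\R\sech^2(t/2)\tanh^2(t/2)\,dt=\frac43$, we have $\int\frac4m|\nabla\rho|^2=\frac134^m$. Hence $\Cov(\NN(B),H)\sim-\frac234^m\iota\,T^m$. The lemma follows from
\[
\Var(\NN(B))\ge\frac{\Cov(\NN(B),H)^2}{\Var(H)}.\qedhere
\]
\end{proof}

\end{document}
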